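\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\KL}{D_{\mathsf{KL}}}
\newcommand{\RS}{\phi_{\mathsf{RS}}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{\bf Detection Thresholds and Likelihood Ratio Fluctuations\\ in Multi-Index Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of testing whether $M$ labelled vectors in $\R^N$ carry structure along a hidden $k$-dimensional subspace, when $k$ is fixed and $M/N\to\alpha$. The setting covers single- and multi-index regression with Gaussian covariates, as well as non-Gaussian component analysis. For every link of finite information and every centered, isotropic, sub-Gaussian product prior, we prove that strong detection and weak recovery have the same threshold $\alpha_c$, given by an explicit variational formula. Below $\alpha_c$ the log-likelihood ratio is asymptotically Gaussian under both hypotheses, with variance $-\frac12\log\det(I-\alpha T)$, where $T$ is a $k^2\times k^2$ matrix built from conditional second moments. Contiguity and the exact error of the best test follow, and a polynomial-time test attains this error to any fixed accuracy. When the subspace is uniformly distributed, these results give the minimax testing error. They hold in the entire range $\alpha<\alpha_c$, even when the second moment of the likelihood ratio is infinite. The proofs combine interpolation and the cavity method with a truncation based on posterior overlaps.
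\end{abstract}

\section{Introduction}

In a multi-index model, a response depends on a high-dimensional covariate only through its projection on an unknown subspace of small dimension. Generalized linear models, phase retrieval, mixtures of regressions and narrow neural networks all have this form. The unsupervised counterpart is non-Gaussian component analysis \citep{BKSSM06,DKS17}. Estimation in these models is well studied when the sample size is proportional to the dimension. Spectral methods undergo a sharp transition, first located for one index \citep{LL20,MM19} and later for several \citep{TDDZLK25,KMP26}. The performance of the Bayes estimator is described by a replica-symmetric formula \citep{BKMMZ19,AMBKMZ18}.

Less is known about a question that comes before estimation: does the response depend on the covariates at all? One would like to know how many samples make it possible to decide with vanishing error, and how small the error can be made with fewer. The usual lower bounds come from second moment computations. For noiseless phase retrieval such a bound matches the spectral threshold \citep{MM19}, but in general the second moment is dominated by rare events. For noisy phase retrieval of a binary vector it is infinite at every sample size. To our knowledge, limit laws for the likelihood ratio in this family were available in two cases only, both without labels. One is the spiked covariance model \citep{OMH13,EJ18,BM18}. The other is the symmetric perceptron \citep{ALS21}, for which \cite{DGHL26} treat general even activations in a second moment regime and on its critical boundary.

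We answer both questions for any number of indices and any link of finite information, at every sample ratio other than the threshold itself. Our argument starts under the alternative, where the posterior can be analyzed by tools from spin glass theory. We show that two draws from the posterior are nearly orthogonal up to the threshold, and we deduce the limit law of the likelihood ratio from this fact.

\subsection{Setup and summary of the results}

Fix $k\ge1$ and let $\gamma=\N(0,I_k)$. Let $Q$ be the law of a pair $(z,y)$, where $z\in\R^k$ and the label $y$ lies in a standard Borel space, and let $\nu$ be the law of $y$. A \emph{frame} is an $N\times k$ matrix $U$ with orthonormal columns. Given $U$, a sample is a pair $(a,y)$ with
\begin{equation}\label{model}
a=Uz+(I_N-UU^\top)g,\qquad (z,y)\sim Q,\quad g\sim\N(0,I_N)\ \text{independent}.
\end{equation}
If $z\sim\gamma$, then $a$ is standard Gaussian and $y$ is a possibly random function of $U^\top a$. This is multi-index regression. If there is no label, \eqref{model} is non-Gaussian component analysis. We assume throughout that $Q$ has a density $f\not\equiv1$ with respect to $\gamma\otimes\nu$, and that
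\begin{equation}\label{assumption}
H(f):=\int f\log f\,\dd(\gamma\otimes\nu)<\infty,\qquad \E_Q\, e^{c|z|^2}<\infty\quad\text{for some }c>0.
\end{equation}
In regression the second condition is automatic, and $H(f)$ is the mutual information between $z$ and $y$. It is finite if $y$ takes finitely many values, or if $y$ is a square-integrable function of $z$ plus Gaussian noise.

Let $P_{\mathsf x}$ be a sub-Gaussian law on $\R^k$ with mean zero and identity covariance. Let $X\in\R^{N\times k}$ have i.i.d.\ rows with law $P_{\mathsf x}$, and set $U=X(X^\top X)^{-1/2}$. On the negligible event that $X^\top X$ is singular, draw $U$ uniformly. We write $\theta=(X,U)$ and denote its law by $\pi$. Under the \emph{planted} law $\P_1$ we draw $\theta$ and observe $M$ independent samples from \eqref{model}. Under the \emph{null} law $\P_0$ the samples are i.i.d.\ with law $\N(0,I_N)\otimes\nu$. The likelihood ratio is
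\begin{equation}\label{LR}
L=\int L_\theta\,\dd\pi(\theta),\qquad L_\theta=\prod_{\mu=1}^M f(U^\top a_\mu,y_\mu).
\end{equation}
We let $N\to\infty$ with $M/N\to\alpha\in(0,\infty)$. For matrices, $A\cdot B=\tr(A^\top B)$, $|A|$ is the Frobenius norm and $\|A\|$ is the operator norm. Monotonicity for symmetric matrices refers to the semidefinite order $\preceq$.

We identify a threshold $\alpha_c$ with the following properties. Above it, the hypotheses can be told apart with vanishing error, and $U$ can be estimated better than by chance. Below it, neither is possible, $\log L$ has a Gaussian limit, and an explicit polynomial statistic is asymptotically optimal.

Several ingredients come from earlier work. \cite{EKJ17} showed, for the spiked Wigner model, that convergence of the posterior overlap leads to a Gaussian likelihood ratio and to contiguity up to the reconstruction threshold. Truncation by posterior overlaps was developed for sparse graphs by \cite{CEJKK18} and \cite{MSS24}. We combine it with small subgraph conditioning \citep{Jan95}, using a matrix-weighted version of the cycles of \cite{BM18} and \cite{ALS21}. The sources of our interpolation arguments are given in Section~\ref{sec:interp}.

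\subsection{Background}

\paragraph{The $\mathsf{RS}$ formula.}
Let $\Q=\{q\in\R^{k\times k}:0\preceq q\preceq I\}$. Let $x\sim P_{\mathsf x}$, $w\sim\gamma$ and $(z,y)\sim Q$ be independent. For $r\succeq0$ and $q\in\Q$ define
\begin{align*}
\psi(r)&=\KL\big(\mathrm{Law}(\sqrt r\,x+w),\gamma\big),\qquad
\psi^*(q)=\sup_{r\succeq0}\big\{\tfrac12 r\cdot q-\psi(r)\big\},\\
\Psi(q)&=\KL\big(\mathrm{Law}(\sqrt q\,z+\sqrt{I-q}\,w,\ y),\ \gamma\otimes\nu\big).
\end{align*}
We have $0\le\Psi\le H(f)$ and $\psi^*\ge0$. The replica-symmetric formula is
\begin{equation}\label{RSformula}
\RS(\alpha,r)=\sup_{q\in\Q}\big\{\alpha\Psi(q)+\tfrac12 r\cdot q-\psi^*(q)\big\}.
\end{equation}
The value $\RS(\alpha,0)$ is the limit of $N^{-1}\KL(\P_1,\P_0)$. For regression with $k=1$, a formula of this type is due to \cite{BKMMZ19}. For $k\ge2$ it was derived by \cite{AMBKMZ18} under a technical hypothesis; they note that later refinements of the method avoid that hypothesis. Here the formula is only a tool. We prove the version we need under \eqref{assumption}.

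The function $\psi$ is convex (see Section~\ref{sec:overlap}), and
\begin{equation}\label{psibounds}
\psi(r)\le C|r|^2\ \text{ for small }r,\qquad
\psi^*(q)\le-\tfrac12\big(\log\det(I-q)+\tr q\big)\ \text{ for }q\prec I.
\end{equation}
The first bound holds because $\psi(r)\le\log\E\exp(x^\top rx')$, where $x'$ is an independent copy of $x$, and $x^\top rx'$ is centered and sub-exponential. For the second, Gaussian inputs maximize mutual information, so $\psi(r)\ge\frac12(\tr r-\log\det(I+r))$. The second bound is an equality when $P_{\mathsf x}=\gamma$.

\paragraph{The second moment.}
Define
\[
S(y)=\E_Q[zz^\top-I\mid y],\qquad T(R)=\E\big[S(y)RS(y)\big]\quad(R\in\R^{k\times k}),\qquad\lambda=\|T\|.
\]
The operator $T$ is self-adjoint, and $1/\lambda$ is the spectral threshold of the works cited above. For two frames with $R=U^\top U'$, the quantity $\chi(R):=\E_0[f(U^\top a,y)f(U'^\top a,y)]$ depends on $R$ only, and $\E_0[L_\theta L_{\theta'}]=\chi(R)^M$.

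\begin{lemma}\label{lem:chi}
The function $\chi$ is finite near $0$ and tends to $1$ at $0$. If $\E_Q[z\mid y]=0$, then
$\chi(R)=1+\frac12R\cdot T(R)+O(|R|^3)$.
\end{lemma}
\begin{proof}
Let $K_R$ be the density, with respect to $\gamma\otimes\gamma$, of two jointly Gaussian standard vectors with cross-covariance $R$. Then $\chi(R)=\E K_R(z,z')$, where $y\sim\nu$ and $z,z'$ are independent draws from $Q(\cdot\mid y)$. By Mehler's formula, the Taylor expansion of $K_R$ at $R=0$ begins with
\[
1+z^\top Rz'+\tfrac12\tr\big[(zz^\top-I)R(z'z'^\top-I)R^\top\big].
\]
For small $R$, the third derivatives of $K_R$ in $R$ are at most $Ce^{c(|z|^2+|z'|^2)/2}$. This is integrable by \eqref{assumption} and Cauchy--Schwarz. Now take expectations given $y$.
\end{proof}

\paragraph{The reconstruction threshold.}
Set
\begin{equation}\label{alphac}
\alpha_c=\inf\Big\{\frac{\psi^*(q)}{\Psi(q)}:\ q\in\Q,\ \Psi(q)>0\Big\}.
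\end{equation}
Thus $\RS(\alpha,0)>0$ exactly when $\alpha>\alpha_c$.

\begin{lemma}\label{lem:threshold}
We have $\alpha_c<\infty$ and $\alpha_c\lambda\le1$. Moreover, $\alpha_c>0$ if and only if $\E_Q[z\mid y]=0$.
\end{lemma}
\begin{proof}
By lower semicontinuity, $\Psi(tI)>0$ for $t<1$ close to $1$. Hence $\alpha_c<\infty$ by \eqref{psibounds}.

Given $y$, the vector $\sqrt q\,z+\sqrt{I-q}\,w$ has mean $\sqrt q\,\E[z\mid y]$ and second moment $I+A$, where $A=\sqrt q\,S(y)\sqrt q$. Comparison with the Gaussian law having these moments gives
\[
\Psi(q)\ge\tfrac12\E\big|\sqrt q\,\E[z\mid y]\big|^2,\qquad \Psi(q)\ge\tfrac12\E\big[\tr A-\log\det(I+A)\big].
\]
Also $\psi^*(tq)\le t^2|q|^2/4+O(t^3)$ as $t\to0$. If $\E[z\mid y]\ne0$, the first inequality at $q=tI$ gives $\alpha_c=0$. The second inequality and Fatou's lemma give $\liminf_{t\to0}t^{-2}\Psi(tq)\ge q\cdot T(q)/4$. Therefore $\alpha_c\, q\cdot T(q)\le|q|^2$ for all $q\succeq0$. Next, take a singular value decomposition $R=O_1\Sigma O_2^\top$ with singular values $s_i$, and put $q_l=O_l\Sigma O_l^\top$. Then
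\[
|R\cdot T(R)|=\Big|\E\sum_{i,j}s_is_j(O_1^\top SO_1)_{ij}(O_2^\top SO_2)_{ij}\Big|\le\big(q_1\cdot T(q_1)\big)^{1/2}\big(q_2\cdot T(q_2)\big)^{1/2}.
\]
Since $|q_l|=|R|$, we get $\alpha_c\lambda\le1$.

Finally, suppose that $\E[z\mid y]=0$. The density that appears in $\Psi(q)$ has squared $L^2$ norm $\chi(q)$, so $\Psi(q)\le\log\chi(q)$. By Lemma~\ref{lem:chi} and the boundedness of $\Psi$, we have $\Psi(q)\le C|q|^2$ on $\Q$. Taking $r=tq$ with $t$ small in \eqref{psibounds} gives $\psi^*(q)\ge c|q|^2$. Hence $\alpha_c>0$.
\end{proof}

\section{Main results}

\subsection{Detection and recovery above the threshold}

\begin{theorem}\label{thm:above}
Let $\alpha>\alpha_c$. Then $\P_1(L\le1)+\P_0(L>1)\to0$. Moreover, there is $\eps>0$ such that a frame $U'$ drawn from the posterior satisfies $\P_1(|U^\top U'|>\eps)\to1$.
\end{theorem}

\subsection{Fluctuations below the threshold}

For $\alpha\lambda<1$, let
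\[
\sigma^2=-\tfrac12\log\det(I-\alpha T),
\]
where the determinant is taken on the $k^2$-dimensional space $\R^{k\times k}$. By Lemma~\ref{lem:threshold}, $\sigma$ is defined for all $\alpha<\alpha_c$. The following theorem is our main result.

\begin{theorem}\label{thm:below}
Let $\alpha<\alpha_c$. Then the following convergences in distribution hold:
\[
\log L\rightsquigarrow\N(-\sigma^2/2,\sigma^2)\ \text{ under }\P_0,\qquad
\log L\rightsquigarrow\N(\sigma^2/2,\sigma^2)\ \text{ under }\P_1.
\]
The laws $\P_0$ and $\P_1$ are mutually contiguous. Every frame $\widehat U$ computed from the data satisfies $\E_1|\widehat U^\top U|^2\to0$.
\end{theorem}

The prior affects the location of $\alpha_c$ but not the limit law. The link enters the limit law only through $T$.

\subsubsection{Strong and weak detection}

\paragraph{Strong detection.}
The \emph{error} of a test is the sum of its Type-I and Type-II errors. Contiguity prevents the error from vanishing. So Theorems~\ref{thm:above} and~\ref{thm:below} show that $\alpha_c$ is the threshold both for strong detection and for weak recovery.

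\paragraph{Weak detection.}
The least possible error is $\mathsf{err}^*=1-D_{\mathsf{TV}}(\P_1,\P_0)=\E_0\min(1,L)$. Its limit follows at once.

\begin{corollary}\label{cor:error}
If $\alpha<\alpha_c$, then $\mathsf{err}^*\to\erfc\big(\sigma/(2\sqrt2)\big)$. If $\alpha>\alpha_c$, then $\mathsf{err}^*\to0$.
\end{corollary}

One does not need to compute $L$ to approach the first of these limits. Let $S_\mu=S(y_\mu)$ and $B_\mu=a_\mu a_\mu^\top-I_N$. For $\ell\ge1$ define
\begin{equation}\label{cycles}
C_\ell=\frac1{N^\ell}\sum_{\mu_1,\dots,\mu_\ell\text{ distinct}}\tr(S_{\mu_1}\cdots S_{\mu_\ell})\,\tr(B_{\mu_1}\cdots B_{\mu_\ell}),\qquad\tau_\ell=\alpha^\ell\tr(T^\ell).
\end{equation}
Since $T=\E[S\otimes S]$, we have $\tr(T^\ell)=\E[\tr(S_1\cdots S_\ell)^2]\ge0$. Set
\[
Y_n=\sum_{\ell\le n}\Big(\frac{C_\ell}{2\ell}-\frac{\tau_\ell}{4\ell}\Big),\qquad\sigma_n^2=\sum_{\ell\le n}\frac{\tau_\ell}{2\ell}.
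\]
For fixed $n$, the statistic $Y_n$ can be computed in polynomial time, and it does not use the prior.

\begin{theorem}\label{thm:test}
For every $\alpha$ and $n$, $Y_n\rightsquigarrow\N(-\sigma_n^2/2,\sigma_n^2)$ under $\P_0$ and $Y_n\rightsquigarrow\N(\sigma_n^2/2,\sigma_n^2)$ under $\P_1$. The error of the test that rejects when $Y_n>0$ tends to $\erfc\big(\sigma_n/(2\sqrt2)\big)$.
\end{theorem}

If $\alpha\lambda<1$, then $\sigma_n\uparrow\sigma$. If $\alpha\lambda\ge1$, then $\tau_\ell\ge1$ for even $\ell$, so $\sigma_n\to\infty$. Polynomial-time tests therefore come arbitrarily close to the optimal error both for $\alpha<\alpha_c$ and for $\alpha\ge1/\lambda$.

\paragraph{Minimax testing.}
When $P_{\mathsf x}=\gamma$, the frame is uniform and $L$ is invariant under rotations of $\R^N$. The likelihood ratio test then has the same Type-II error for every $U$, so it is minimax. Together with \eqref{psibounds}, this gives a statement with no prior.

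\begin{corollary}
Consider testing $\P_0$ against \eqref{model} with an arbitrary unknown frame $U$. Let
\[
\alpha_{\mathrm{mm}}=\inf_{0\preceq q\prec I,\ \Psi(q)>0}\frac{-\log\det(I-q)-\tr q}{2\Psi(q)}.
\]
The minimax error tends to $\erfc\big(\sigma/(2\sqrt2)\big)$ if $\alpha<\alpha_{\mathrm{mm}}$, and to $0$ if $\alpha>\alpha_{\mathrm{mm}}$.
\end{corollary}

\paragraph{Examples.}
For $k=1$ we have $\lambda=\E[(\E[z^2-1\mid y])^2]$ and $\sigma^2=-\frac12\log(1-\alpha\lambda)$.
\begin{itemize}
\item Let $y=z^2+\text{Gaussian noise}$, with $z\sim\gamma$ and a Rademacher prior. Here $\int f^2$ is a constant multiple of the integral over $\R$ of the ratio between the densities of $y$ at half and at full noise variance. This ratio has a positive limit at $+\infty$, so $\int f^2=\infty$. Hence $\E_0L^2\ge2^{-N}(\int f^2)^M=\infty$ for all $M\ge1$. Theorem~\ref{thm:below} nevertheless applies, and $\alpha_c>0$.
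\item Let $y=\operatorname{sign}(z_1\cdots z_k)$ with $z\sim\gamma$. For $k=2$ the eigenvalues of $T$ are $\pm4/\pi^2$, each of multiplicity two, so $\sigma^2=-\log(1-16\alpha^2/\pi^4)$. For $k\ge3$ we have $T=0$, and the total variation distance jumps from $0$ to $1$ at $\alpha_c\in(0,\infty)$.
\item With no label and $z\sim\N(0,1+h)$, we get $\sigma^2=-\frac12\log(1-\alpha h^2)$, in agreement with \cite{OMH13}.
\end{itemize}

We do not treat $\alpha=\alpha_c$, nor links with $H(f)=\infty$, such as noiseless real-valued ones. We make no claim about efficient tests being optimal when $\alpha_c<\alpha<1/\lambda$.

\section{Overlap convergence}\label{sec:overlap}

We enlarge the model by side information. For a $k\times k$ matrix $r\succeq0$, we also observe $s=X\sqrt r+W$, where $W$ has i.i.d.\ standard Gaussian entries. Under the null, $s=W$. The likelihood ratio becomes
\[
L(M,r)=\int L_\theta\,\exp\Big(s\cdot(X\sqrt r)-\tfrac12|X\sqrt r|^2\Big)\dd\pi(\theta).
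\]
From now on $\E$ refers to the planted law unless stated otherwise. We write $\langle\cdot\rangle$ for the average over independent draws $\theta^1,\theta^2,\dots$ from the posterior, called replicas. Define
\begin{gather*}
D(M,r)=\E\log L(M,r),\qquad m=\langle X\rangle,\qquad\hat q=m^\top m/N,\qquad q(M,r)=\E\hat q\in\Q,\\
\Delta_\eta(M,r)=\tr\big[q(M,r+\eta I)-q(M,r)\big].
\end{gather*}

\paragraph{The Nishimori property.}
By Bayes' rule, the planted $\theta$ can be treated as one more replica. In particular $\E\langle|X|^2\rangle=Nk$. By the law of large numbers,
\begin{equation}\label{UX}
\E\big\langle|U-X/\sqrt N|^2\big\rangle=\int|U-X/\sqrt N|^2\,\dd\pi\longrightarrow0.
\end{equation}

\paragraph{Monotonicity.}
The mutual information of a Gaussian channel is a concave function of the signal-to-noise matrix. Its gradient is half the error covariance, which is nonincreasing in that matrix \citep{RPD18}. Applied conditionally on the samples, this gives
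\begin{equation}\label{immse}
\nabla_rD(M,r)=\tfrac N2\,q(M,r),\qquad r\mapsto q(M,r)\ \text{is nondecreasing},
\end{equation}
and shows that $D(0,r)=N\psi(r)$ is convex. Next, $D(M+1,r)-D(M,r)$ is the mean divergence from the null of the conditional law of a new sample. Conditioning on more increases this quantity, by convexity. Hence
\begin{equation}\label{increments}
D(M+1,r)-D(M,r)\ \text{is nondecreasing in $M$ and lies in }[0,H(f)].
\end{equation}

\begin{proposition}\label{prop:RS}
We have $D(M,0)/N\to\RS(\alpha,0)$, and $\limsup D(M,r)/N\le\RS(\alpha,r)$ for $r\succ0$. For every $\delta>0$, $\P_1\big(\log L\ge N(\RS(\alpha,0)-\delta)\big)\to1$.
\end{proposition}

This is proved in Section~\ref{sec:interp}. The next lemma says that overlaps concentrate under the posterior whenever a little more side information brings little gain.

\begin{lemma}\label{lem:thermal}
Fix $\eta>0$. Uniformly in $M$ and $r$, with $C$ depending only on $k$,
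\[
\E\Big\langle\big|(U^1)^\top U^2-\hat q\big|+\big|(U^1)^\top m/\sqrt N-\hat q\big|\Big\rangle\le C\sqrt{\Delta_\eta(M,r)}+o(1).
\]
\end{lemma}
\begin{proof}
View $X$ as a vector in $\R^{Nk}$. Let $\kappa_1$ be the top eigenvalue of its posterior covariance, with unit eigenvector $e$. Observing in addition $s'=\sqrt\eta X+W'$ amounts to replacing $r$ by $r+\eta I$. Let $m'$ be the new posterior mean. The estimate $e\cdot s'/\sqrt\eta$ of $e\cdot X$ has mean squared error $1/\eta$. Therefore
\[
N\Delta_\eta=\E|m'-m|^2\ge\E\big(e\cdot(m'-m)\big)^2\ge\E\kappa_1-1/\eta.
\]
For any fixed $b\in\R^{N\times k}$ we have $\langle|(X-m)^\top b|^2\rangle\le k\kappa_1|b|^2$. Take $b=m$ and $b=X^2$, and apply Cauchy--Schwarz. This shows that $\E\langle|(X^1-m)^\top m|\rangle$ and $\E\langle|(X^1-m)^\top X^2|\rangle$ are both at most $k\sqrt{N\E\kappa_1}$. Divide by $N$ and use \eqref{UX}.
\end{proof}

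\begin{theorem}\label{thm:overlap}
If $\alpha<\alpha_c$ and $r=0$, then $\E\langle|(U^1)^\top U^2|\rangle\to0$.
\end{theorem}
\begin{proof}
Let $c=1-\alpha/\alpha_c$. Then $\alpha\Psi-\psi^*\le-c\psi^*$, so
\[
\RS(\alpha,r)\le\sup_q\big\{\tfrac12r\cdot q-c\psi^*(q)\big\}\le c\,\psi(r/c)=O(|r|^2).
\]
By \eqref{immse}, $\frac{N\eta}2\tr q(M,\eta I)\le D(M,2\eta I)$. Proposition~\ref{prop:RS} then gives $\limsup\tr q(M,\eta I)\le C\eta$ for small $\eta$. The quantity $\tr q(M,\eta I)$ bounds both $\Delta_\eta(M,0)$ and the value of $\E|\hat q|$ at $r=0$. Apply Lemma~\ref{lem:thermal} and let $\eta\to0$.
\end{proof}

\section{The interpolation method}\label{sec:interp}

Call a probability density $f$ with respect to $\gamma\otimes\nu$ \emph{regular} if $1/K\le f\le K$ for some $K$, and each of its derivatives in $z$ is bounded uniformly in $(z,y)$. We allow its label marginal to differ from $\nu$; the null law is unchanged. In Sections~\ref{sec:lower}, \ref{sec:upper} and~\ref{sec:cavity}, $f$ is regular. The Appendix removes this restriction.

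Let $F_q(v,y)=\E f(v+\sqrt{I-q}\,w,y)$. Then $\Psi(q)=\E[(F_q\log F_q)(v,y)]$, where $v\sim\N(0,q)$ and $y\sim\nu$ are independent. Differentiating in $q$ and integrating by parts in the Gaussian variables gives
\[
\nabla\Psi(q)=\tfrac12J(q),\qquad J(q)=\E\Big[\frac{\nabla_vF_q\,\nabla_vF_q^\top}{F_q}(v,y)\Big].
\]
The matrix $J$ is bounded, continuous and positive semidefinite. So $\Psi$ is Lipschitz and nondecreasing. For $q\preceq q'$ we have $F_q(v,y)=\E F_{q'}(v+\sqrt{q'-q}\,w,y)$, and likewise for the gradient. Since $(t,u)\mapsto u^2/t$ is convex, $J$ is nondecreasing. The function $\Psi$ need not be convex when $k\ge2$, and we will use only these monotonicity properties.

Both bounds below rest on the following estimate, proved in Section~\ref{sec:cavity}.

\begin{proposition}\label{prop:cavity}
Fix $\eta\in(0,1]$. Uniformly for $j/N$ and $r$ in bounded sets,
\[
\big|D(j+1,r)-D(j,r)-\Psi(q(j,r))\big|\le C\Delta_\eta(j,r)^{1/4}+o(1),
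\]
where $C$ depends only on $f$ and $k$.
\end{proposition}

\subsection{The lower bound}\label{sec:lower}

We remove the samples one at a time and compensate with side information, along a path that depends on the system. This is the adaptive interpolation of \cite{BM19}. A secant velocity like ours is used for spin glasses by \cite{CCM26}. The path preserves the semidefinite order, and this property gives the required concentration.

Fix $q^\circ\in\Q$ and an integer $n$, and let $\eta=n^{-2}$. Put $V(q)=\int_0^1J(tq+(1-t)q^\circ)\,\dd t$. Then $V$ is bounded, positive semidefinite and nondecreasing, and
\begin{equation}\label{secant}
\Psi(q)-\tfrac12V(q)\cdot q=\Psi(q^\circ)-\tfrac12V(q)\cdot q^\circ.
\end{equation}
For $0\le i\le n$ define, by downward induction on $j$,
\[
r_M^i=i\eta I,\qquad r_{j-1}^i=r_j^i+\frac1NV\big(q(j-1,r_j^i)\big).
\]
These matrices stay in a bounded set. Since $r\mapsto V(q(j-1,r))$ is nondecreasing, induction gives $r_j^{i+1}\succeq r_j^i+\eta I$. With $\Delta_j^i=\Delta_\eta(j-1,r_j^i)$, it follows that
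\begin{equation}\label{telescope}
\sum_{i=0}^{n-1}\Delta_j^i\le\sum_{i=0}^{n-1}\tr\big[q(j-1,r_j^{i+1})-q(j-1,r_j^i)\big]\le k.
\end{equation}

Fix $i<n$ and drop it from the notation. Write $q_j=q(j-1,r_j)$ and $V_j=V(q_j)$. For large $N$ we have $V_j/N\preceq\eta I$, so \eqref{immse} gives
\[
D(j-1,r_{j-1})-D(j-1,r_j)\le\tfrac12V_j\cdot q_j+C\Delta_j.
\]
By Proposition~\ref{prop:cavity} and \eqref{secant},
\[
D(j,r_j)-D(j-1,r_{j-1})\ge\Psi(q^\circ)-\tfrac12V_j\cdot q^\circ-C\Delta_j^{1/4}-o(1).
\]
Sum over $j$, and use $\sum_jV_j\preceq Nr_0$ and $\psi(r_0)-\frac12r_0\cdot q^\circ\ge-\psi^*(q^\circ)$. This gives
\[
D(M,i\eta I)\ge M\Psi(q^\circ)-N\psi^*(q^\circ)-C\sum_{j=1}^M(\Delta_j^i)^{1/4}-o(N).
\]
The left side is at most $D(M,0)+Nk/(2n)$. By \eqref{telescope} and concavity, the average over $i$ of $(\Delta_j^i)^{1/4}$ is at most $(k/n)^{1/4}$. Average over $i$, let $N\to\infty$ and then $n\to\infty$, and optimize over $q^\circ$. We obtain
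\[
\liminf D(M,0)/N\ge\RS(\alpha,0).
\]

\subsection{The upper bound}\label{sec:upper}

We compare $D/N$ with a smooth version of $\RS$ at a contact point, as in the Hamilton--Jacobi approach \citep{CMX22,DM24}. Formula \eqref{RSformula} defines a convex Lipschitz function $\phi$ of all real $\alpha$ and all symmetric $r$. For $r\succeq0$ we have $\phi(0,r)=\psi(r)$, because $\psi$ is convex and $2\nabla\psi(r)\in\Q$. Also $\phi(\alpha,r)\ge\psi(r)$ for $\alpha\ge0$.

\begin{lemma}\label{lem:subgrad}
If $(b,p/2)$ is a subgradient of $\phi$ at $(\alpha',r')$ with $\alpha'>0$, then $p\in\Q$ and $b\ge\Psi(p)$.
\end{lemma}
\begin{proof}
Subgradients lie in the closed convex hull of the slopes in \eqref{RSformula}, so $p\in\Q$. For all $r\succeq0$,
\[
\psi(r)=\phi(0,r)\ge\phi(\alpha',r')-\alpha'b+\tfrac12p\cdot(r-r').
\]
Hence $\psi^*(p)\le\alpha'b+\frac12p\cdot r'-\phi(\alpha',r')$. Taking $q=p$ in \eqref{RSformula} gives $\alpha'\Psi(p)\le\alpha'b$.
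\end{proof}

For $\eps\in(0,1)$, let $\phi_\eps(\xi)=\min_{\xi'}\{\phi(\xi')+|\xi-\xi'|^2/(2\eps)\}$ be the Moreau envelope of $\phi$. Its gradient is $1/\eps$-Lipschitz, and $|\phi_\eps-\phi|\le C_0\eps$. Moreover, $\nabla\phi_\eps(\xi)$ is a subgradient of $\phi$ at a point within distance $C_0\eps$ of $\xi$. For $\delta,\kappa>0$, integers $0\le j\le M$ and $r\succ0$, set
\[
\Theta(j,r)=\frac{D(j,r)}N-\phi_\eps\Big(\frac jN,r\Big)-\delta\frac jN-\kappa(\tr r-\log\det r).
\]
By \eqref{increments}, $D(j,r)\le N\psi(r)+jH(f)$, so the sum of the first three terms is bounded above. The last term is negative and tends to $-\infty$ at infinity and at the boundary of the cone. Thus $\Theta$ has a maximizer $(j,r)$, and $r$ lies in a compact set of positive definite matrices that does not depend on $N$.

Suppose that $j/N>C_0\eps$, and write $\nabla\phi_\eps(j/N,r)=(b,p/2)$. Lemma~\ref{lem:subgrad} gives $b\ge\Psi(p)$. We draw three consequences of maximality.

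First, $\Theta(j,r)\ge\Theta(j-1,r)$. Together with \eqref{increments}, this gives
\[
D(j+1,r)-D(j,r)\ge b+\delta-\frac1{\eps N}.
\]

Second, stationarity in $r$ gives $q(j,r)=p+2\kappa(I-r^{-1})\preceq p+2\kappa I$. Divide by $1+2\kappa$, so that both sides lie in $\Q$. Since $\Psi$ is nondecreasing and Lipschitz, $\Psi(q(j,r))\le\Psi(p)+C\kappa$.

Third, $\Theta(j,r+2\eta I)\le\Theta(j,r)$. Using stationarity and the Lipschitz gradients of the subtracted terms, we get
\[
\frac\eta2\Delta_\eta(j,r)\le\frac{D(j,r+2\eta I)-D(j,r)}N-\eta\tr q(j,r)\le C'\eta^2,
\]
where $C'$ does not depend on $N$ or $\eta$.

Inserting these three facts in Proposition~\ref{prop:cavity} yields $\delta\le C\kappa+C(2C'\eta)^{1/4}+o(1)$. This is false for large $N$ if we choose first $\kappa$ and then $\eta$ small enough. Hence $j/N\le C_0\eps$ for small $\kappa$ and large $N$, and so $\max\Theta\le C\eps$. Evaluate $\Theta$ at $(M,r)$ for any fixed $r\succ0$. Letting $N\to\infty$, then $\kappa\to0$, then $\delta,\eps\to0$, we find
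\[
\limsup D(M,r)/N\le\RS(\alpha,r).
\]
The same bound follows at $r=0$, since $D$ is nondecreasing in $r$ and $\RS$ is continuous.

This proves the first two claims of Proposition~\ref{prop:RS} for regular $f$. The third follows from Lemma~\ref{lem:conc} below. The Appendix extends all three to every $f$ satisfying \eqref{assumption}.

\subsection{Proof of Theorem~\ref{thm:above}}

Let $c=\RS(\alpha,0)/2>0$. By Proposition~\ref{prop:RS}, $\P_1(L\ge e^{cN})\to1$. Hence $\P_1(L\le1)\to0$, and $\P_0(L>1)=\E_1[L^{-1}\ind\{L>1\}]\to0$. For a posterior draw $U'$,
\begin{align*}
\P_1\big(|U^\top U'|\le\eps,\ L\ge e^{cN}\big)
&=\E_0\Big[\frac{\ind\{L\ge e^{cN}\}}L\iint_{|U^\top U'|\le\eps}L_\theta L_{\theta'}\,\dd\pi(\theta)\,\dd\pi(\theta')\Big]\\
&\le e^{-cN}\sup_{|R|\le\eps}\chi(R)^M.
\end{align*}
By Lemma~\ref{lem:chi}, this tends to zero when $\eps$ is small enough. \qed

\section{The cavity method}\label{sec:cavity}

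We now prove Proposition~\ref{prop:cavity}. All estimates are uniform for $j/N$ and $r$ in bounded sets. We write $q=q(j,r)$ and $\Delta=\Delta_\eta(j,r)\le k$.

\subsection{Preliminary bounds}

The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:conc}
For regular $f$, $\E|\log L(j,r)-D(j,r)|=o(N)$.
\end{lemma}

\begin{lemma}\label{lem:quenched}
We have $\E|\hat q-q|\le C\Delta+o(1)$, where $C$ depends only on $k$.
\end{lemma}
\begin{proof}
Fix a unit vector $v\in\R^k$ and let $B=\eta vv^\top$. Observe in addition $s'=X\sqrt B+W'$, and let $\Lambda$ be the resulting increase of the log-likelihood ratio. The new ratio has the law of $L(j,r+B)$. So $\E|\Lambda-\E\Lambda|=o(N)$ by Lemma~\ref{lem:conc}. By \eqref{immse},
\[
\E\Lambda\le\tfrac{N\eta}2(v^\top qv+\Delta).
\]
Given the old data, the mean of $\Lambda$ is the divergence of the conditional law of $s'$ from the standard Gaussian. This is at least half the squared norm of the conditional mean of $s'$, which is $\frac{N\eta}2v^\top\hat qv$. Therefore
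\[
\E\big(v^\top(\hat q-q)v-\Delta\big)_+\le\frac2{N\eta}\E|\Lambda-\E\Lambda|=o(1).
\]
Since $\hat q-q$ has mean zero, $\E|v^\top(\hat q-q)v|\le2\Delta+o(1)$. Finitely many vectors $v$ determine a symmetric matrix, so the lemma follows.
\end{proof}

\subsection{Adding one sample}

Let $(a,y)$ be a null sample, independent of the data, and let $\rho=\langle f(U^\top a,y)\rangle$. A change of measure gives
\[
D(j+1,r)-D(j,r)=\E[\rho\log\rho].
\]
We compare $\rho$ with $\bar\rho=F_q(m^\top a/\sqrt N,y)$. Let $\Gamma$ be the Gram matrix of the $3k$ columns of $(U^1,U^2,m/\sqrt N)$. Averaging over $(a,y)$ gives $\E_{a,y}(\rho-\bar\rho)^2=\langle h(\Gamma)\rangle$, where
\[
h(\Gamma)=\E\big[(f(z^1,y)-F_q(v,y))(f(z^2,y)-F_q(v,y))\big],\qquad(z^1,z^2,v)\sim\N(0,\Gamma),\quad y\sim\nu.
\]
The integrand has bounded second derivatives. So, by Gaussian interpolation, $h$ is Lipschitz on positive semidefinite matrices, with a constant that depends only on $f$ and $k$. It vanishes at
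\[
\Gamma_q=\begin{pmatrix}I&q&q\\q&I&q\\q&q&q\end{pmatrix},
\]
because there $z^1$ and $z^2$ are independent with law $\N(v,I-q)$ given $v$. Lemmas~\ref{lem:thermal} and~\ref{lem:quenched} give $\E\langle|\Gamma-\Gamma_q|\rangle\le C\sqrt\Delta+o(1)$. Hence $\E|\rho-\bar\rho|\le C\Delta^{1/4}+o(1)$.

Both $\rho$ and $\bar\rho$ lie in $[1/K,K]$, where $t\log t$ is Lipschitz. Finally, $\E_{a,y}[\bar\rho\log\bar\rho]$ is a Lipschitz function of $\hat q$, and it equals $\Psi(q)$ at $\hat q=q$. Another use of Lemma~\ref{lem:quenched} proves Proposition~\ref{prop:cavity}. \qed

\section{Proof of Theorems~\ref{thm:below} and~\ref{thm:test}}

We return to a general $f$, with no side information.

\subsection{Fluctuations of the cycle statistics}

\begin{proposition}\label{prop:cycles}
Fix $n$. The variables $C_1,\dots,C_n$ converge jointly in law to independent Gaussians with variances $2\ell\tau_\ell$. Their means are $0$ under $\P_0$ and $\tau_\ell$ under $\P_1$.
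\end{proposition}
\begin{proof}
\emph{The null law.} Condition on the labels, and expand
\begin{equation}\label{expand}
\tr(B_{\mu_1}\cdots B_{\mu_\ell})=\sum_{i_1,\dots,i_\ell}\prod_{t=1}^\ell\big(a_{\mu_ti_t}a_{\mu_ti_{t+1}}-\delta_{i_ti_{t+1}}\big),\qquad i_{\ell+1}=i_1.
\end{equation}
Since the $\mu_t$ are distinct, each summand is a Wick product of $2\ell$ Gaussian variables. Represent it by a polygon with vertices $i_1,\mu_1,\dots,i_\ell,\mu_\ell$ and one side for each Gaussian factor.

We use the diagram formula \citep{PT11}. It says that the joint cumulant of $p$ Wick products is a sum over the pairings of their factors that connect all $p$ products and have no pair inside one product. Each pairing contributes the product of the covariances of its pairs. Here the covariance is $1$ if the paired sides carry the same $(\mu,i)$, and $0$ otherwise.

Consider such a pairing for $C_{\ell_1},\dots,C_{\ell_p}$. Glue the paired sides, matching sample vertices with sample vertices. The result is a closed connected surface with $p$ faces, $e=\sum_t\ell_t$ edges and some number $u$ of vertices. Its Euler characteristic satisfies $u-e+p\le2$. We have $|\tr(S_{\mu_1}\cdots S_{\mu_\ell})|\le k\prod_t\|S_{\mu_t}\|$, and $S(y)$ has all moments by \eqref{assumption}. So each coordinate vertex contributes at most $N$, and each sample vertex contributes at most a sum $\sum_\mu\|S_\mu\|^d=O_{\P}(N)$. The pairing therefore contributes $O_{\P}(N^{u-e})=O_{\P}(N^{2-p})$. Thus the conditional cumulants of order $p\ge3$ tend to zero in probability.

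For $p=2$, pairings exist only if $\ell_1=\ell_2=\ell$. Every vertex of the surface comes from both polygons, so $u\le2\ell$. Equality holds exactly for the $2\ell$ pairings given by the rotations and reflections that preserve the type of the vertices. These leave the weight unchanged, because the $S_\mu$ are symmetric. By the law of large numbers for $U$-statistics, each of them contributes
\[
N^{-\ell}\sum_{\mu_1,\dots,\mu_\ell\text{ distinct}}\tr(S_{\mu_1}\cdots S_{\mu_\ell})^2\longrightarrow\tau_\ell.
\]
The other pairings contribute $O_{\P}(1/N)$. The conditional means are zero, so the method of moments applies.

\smallskip
\emph{The planted law.} The $C_\ell$ are rotation invariant, so we may take the columns of $U$ to be the first $k$ basis vectors. Then $a_\mu=(z_\mu,b_\mu)$, where the $b_\mu\sim\N(0,I_{N-k})$ are independent of all the $(z_\mu,y_\mu)$. Split \eqref{expand} according to which of the indices $i_t$ exceed $k$. Call these the noise indices.

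If all indices are noise indices, we obtain the null statistics in dimension $N-k$, up to factors tending to $1$. If there are none, we obtain a $U$-statistic. Since $\E[z_\mu z_\mu^\top-I\mid y_\mu]=S_\mu$, it converges in probability to $\alpha^\ell\,\E[\tr(S_1\cdots S_\ell)^2]=\tau_\ell$.

Now fix a pattern with $d$ noise indices, $1\le d<\ell$, which form $c\ge1$ maximal runs around the cycle. Exactly $d+c$ of the samples are adjacent to a noise index. Given the $(z_\mu,y_\mu)$, each summand is a Wick product in the $b_\mu$. Consider the second moment of this part of $C_\ell$. A pair of summands contributes only if they have the same set of noise indices and the same set of $d+c$ adjacent samples. The number of such pairs is
\[
O\big(N^dM^{d+c}M^{2(\ell-d-c)}\big)=O(N^{2\ell-c}).
\]
Each has bounded expectation by H\"older's inequality. After normalization by $N^{-2\ell}$, the second moment is $O(1/N)$. So the mixed patterns are negligible.
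\end{proof}

The limit laws in Theorem~\ref{thm:test} follow, and so does the formula for the error when $\sigma_n>0$. If $\sigma_n=0$, then $Y_n=0$ almost surely and the error is $1=\erfc(0)$. This proves Theorem~\ref{thm:test}.

\subsection{A truncated second moment}

\begin{proposition}\label{prop:truncate}
If $\alpha<\alpha_c$, there is a function $\widetilde L$ of the data such that $0\le\widetilde L\le L$, $\E_0(L-\widetilde L)\to0$ and $\limsup\E_0\widetilde L^2\le e^{\sigma^2}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:threshold}, $\E[z\mid y]=0$ and $\alpha\lambda<1$. For a small fixed $\eps>0$, let
\[
\mathcal G=\{\theta:\|X^\top X/N-I\|\le\eps\},\qquad\mathcal A(\theta)=\{\theta'\in\mathcal G:|U^\top U'|\le\eps\}.
\]
Let $\mathcal B$ be the event that $\theta\in\mathcal G$ and the posterior mass of $\mathcal A(\theta)$ is at least $1-\delta_N$. By Theorem~\ref{thm:overlap} and the Nishimori property, we can choose $\delta_N\to0$ so that $\P_1(\mathcal B)\to1$, where $\theta$ is the planted value. Define $\widetilde L=\int L_\theta\ind_{\mathcal B}\,\dd\pi(\theta)$. Then $\E_0(L-\widetilde L)=\P_1(\mathcal B^c)\to0$.

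On $\mathcal B$ we have $(1-\delta_N)L\le\int_{\mathcal A(\theta)}L_{\theta'}\,\dd\pi(\theta')$. Hence
\begin{equation}\label{second}
(1-\delta_N)\,\E_0\widetilde L^2\le(1-\delta_N)\,\E_0[\widetilde LL]\le\E\big[\chi(R)^M\ind\{\theta,\theta'\in\mathcal G,\ |R|\le\eps\}\big],
\end{equation}
where $\theta,\theta'$ are now independent with law $\pi$, and $R=U^\top U'$.

By the central limit theorem, $\sqrt NR$ converges in law to a $k\times k$ matrix $G$ with i.i.d.\ standard Gaussian entries. By Lemma~\ref{lem:chi}, the integrand in \eqref{second} converges in law to $\exp(\frac\alpha2G\cdot T(G))$. This has mean $\det(I-\alpha T)^{-1/2}=e^{\sigma^2}$. It remains to check uniform integrability.

Fix $\alpha\lambda<\beta<\beta'<1$ and let $R_0=X^\top X'/N$. For $|E|=1$, the variable $x^\top Ex'$ is centered, has variance one, and is sub-exponential uniformly in $E$. Its log-Laplace transform at small $t$ is therefore at most $t^2/2+C|t|^3$. Chernoff's bound and a finite net of matrices $E$ give $t_0>0$ such that
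\[
\P(|R_0|>t)\le Ce^{-\beta'Nt^2/2}\qquad(0\le t\le t_0).
\]
For $\theta,\theta'\in\mathcal G$ we have $(1-\eps)|R|\le|R_0|\le(1+\eps)|R|$. So, for small $\eps$ and large $N$, Lemma~\ref{lem:chi} bounds the integrand in \eqref{second} by
\[
\zeta=e^{\beta N|R_0|^2/2}\,\ind\{|R_0|\le t_0\}.
\]
The tail bound gives $\P(\zeta>u)\le Cu^{-\beta'/\beta}$ for $u\ge1$. Since $\beta'/\beta>1$, the family is uniformly integrable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:below}}

Fix $n$ and $b>0$, and let $Z=\min(e^{Y_n},b)$. Since $Z$ is bounded, $\E_0[\widetilde LZ]=\E_1Z+o(1)$. Let $Y^\pm\sim\N(\pm\sigma_n^2/2,\sigma_n^2)$. By Theorem~\ref{thm:test} and Proposition~\ref{prop:truncate},
\[
\limsup_N\E_0(\widetilde L-Z)^2\le e^{\sigma^2}-2\,\E\min(e^{Y^+},b)+\E\min(e^{Y^-},b)^2.
\]
As $b\to\infty$, the right side tends to $e^{\sigma^2}-e^{\sigma_n^2}$, and $\limsup_N\P_0(Z\ne e^{Y_n})$ tends to zero. Since $\sigma_n\to\sigma$, we conclude that for every $\delta>0$,
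\[
\lim_{n\to\infty}\limsup_{N\to\infty}\P_0\big(|L-e^{Y_n}|>\delta\big)=0.
\]
Hence $L$ converges in law under $\P_0$ to the exponential of a $\N(-\sigma^2/2,\sigma^2)$ variable. This limit is positive and has mean one. Le Cam's first lemma gives mutual contiguity, and his third lemma gives the limit under $\P_1$ \citep[Chapter~6]{vdV98}.

Finally, for any frame $\widehat U$ computed from the data,
\[
\E_1|\widehat U^\top U|^2=\E\big[\widehat U\widehat U^\top\cdot\langle UU^\top\rangle\big]\le\sqrt k\,\E\big|\langle UU^\top\rangle\big|=\sqrt k\,\E\Big[\big\langle|(U^1)^\top U^2|^2\big\rangle^{1/2}\Big].
\]
The overlap is bounded, so this tends to zero by Theorem~\ref{thm:overlap}. \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:conc}}

Given $\theta$, the samples and $W$ are independent. Changing one sample changes $\log L(j,r)$ by at most $2\log K$, and the gradient in $s$ is $m\sqrt r$. The Efron--Stein and Gaussian Poincar\'e inequalities give
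\[
\E\operatorname{Var}(\log L(j,r)\mid\theta)\le2j(\log K)^2+\|r\|\,\E|m|^2=O(N).
\]
It remains to control $\Phi(\theta)=\E[\log L(j,r)\mid\theta]$. We claim that
\begin{equation}\label{Lip}
|\Phi(\theta)-\Phi(\tilde\theta)|\le CN\|U-\tilde U\|+C\big(\sqrt N+|X|+|\tilde X|\big)|X-\tilde X|.
\end{equation}

Generate the two data sets from the same $(z_\mu,y_\mu,g_\mu)$ and the same $W$. Let $A$ and $\tilde A$ be the matrices with rows $a_\mu$ and $\tilde a_\mu$. By \eqref{model} and the standard bound on the norm of a Gaussian matrix, $\E\|A-\tilde A\|\le C\sqrt N\|U-\tilde U\|$. Since $\log f$ is Lipschitz in $z$, replacing $A$ by $\tilde A$ changes every $\log L_{\theta'}$ by at most $C\sqrt j\,\|A-\tilde A\|$. This gives the first term of \eqref{Lip}.

For the second term, consider arbitrary data. The log-likelihood of any $\theta'$ is at most $j\log K+|s|^2/2$. By Jensen's inequality, $\log L(j,r)\ge-j\log K-\frac N2\tr r$. So the divergence of the posterior from $\pi$ is at most $C(N+|s|^2)$. The entropy inequality and the sub-Gaussianity of $P_{\mathsf x}$ give $\langle|X|^2\rangle\le C(N+|s|^2)$. Hence the gradient in $s$ has norm at most $C(\sqrt N+|s|)$. Integrating along the segment from $s$ to $\tilde s$ proves \eqref{Lip}.

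The function $\Phi$ is invariant under permutations of the rows. Let $\tilde\theta$ be an independent copy of $\theta$, and permute its rows so as to minimize $|X-\tilde X|$. The two empirical measures converge to $P_{\mathsf x}$ in the quadratic Wasserstein distance, so $\E|X-\tilde X|^2=o(N)$. Then $\E\|U-\tilde U\|\to0$ by \eqref{UX}. Thus $\E|\Phi-\E\Phi|\le\E|\Phi(\theta)-\Phi(\tilde\theta)|=o(N)$. \qed

\subsection{Proof of Proposition~\ref{prop:RS} for general densities}

Clip $f$ to $[1/K,K]$ and normalize it. Then apply the Ornstein--Uhlenbeck semigroup in $z$, for a time so short that the change in $L^1$ is at most $1/K$. For large $K$, the result $f^K$ is regular and takes values in $[1/(2K),2K]$. Let $\eps=\frac12\|f-f^K\|_1$; we may assume $\eps>0$. Since $\log K\int_{f>K}f\le\int_{f>K}f\log f\to0$, we have $\eps\log K\to0$. Write
\[
f=(1-\eps)f_0+\eps f_1,\qquad f^K=(1-\eps)f_0+\eps f_2,\qquad(1-\eps)f_0=\min(f,f^K),
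\]
where $f_0,f_1,f_2$ are probability densities. Then
\[
\eps H(f_1)\le\int(f-f^K)_+\log_+f+\eps\log\frac1\eps,\qquad\eps H(f_2)\le\eps\log\frac{2K}\eps.
\]
The integral tends to zero by dominated convergence. So, with $h_2$ the binary entropy,
\[
\omega_K:=h_2(\eps)+\eps H(f_1)+\eps H(f_2)\longrightarrow0\qquad(K\to\infty).
\]

We use the following standard fact. The divergence of a mixture from a fixed law is at most the average of the divergences of its components. It is at least that average minus the entropy of the mixing weights.

Let $\mathcal S$ be the random set of samples drawn from $f_1$. Given $\mathcal S$, the divergence of all the data is at least that of the data outside $\mathcal S$, side information included. It exceeds the latter by at most $|\mathcal S|H(f_1)$, by the chain rule and convexity. Let $D_0$ be the average over $\mathcal S$ of the divergence of the data outside $\mathcal S$. Then
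\[
D_0-Mh_2(\eps)\le D(M,r)\le D_0+M\eps H(f_1).
\]
The same bounds hold for $f^K$, with the same $D_0$ and with $f_2$ in place of $f_1$. Marking the quantities attached to $f^K$ by a superscript, we get $|D-D^K|\le M\omega_K$. The same argument for a single pair $(z,y)$ gives $\sup_\Q|\Psi-\Psi^K|\le\omega_K$. Hence $|\RS-\RS^K|\le\alpha\omega_K$, and the first two claims of Proposition~\ref{prop:RS} pass from $f^K$ to $f$.

For the third claim, couple the two planted data sets so that they differ only on $\mathcal S$. The values of $\log L^K$ at the two data sets differ by at most $2|\mathcal S|\log(2K)$, and $|\mathcal S|/N\to\alpha\eps$ in probability. Also $\E_1[L^K/L]\le1$, so $\log L\ge\log L^K-\sqrt N$ with $\P_1$-probability tending to one. By the regular case, with $\P_1$-probability tending to one,
\[
\frac1N\log L\ge\RS(\alpha,0)-\alpha\omega_K-3\alpha\eps\log(2K).
\]
Letting $K\to\infty$ completes the proof. \qed

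\end{document}
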